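\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bs}{\dot{\mathfrak{B}}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vt}{\vartheta}

\begin{document}
\title{Sharp thresholds between global existence and blow-up for the axisymmetric non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional viscous, non-resistive MHD equations with swirl-free axisymmetric velocity and azimuthal magnetic field. Smooth solutions of this form are known to be global. We find the sharp regularity thresholds for the local solutions in $\Bs^{3/p-1}_{p,1}\times\Bs^{3/p}_{p,1}$ constructed in \cite{LTY}. Finite energy data of any size give global solutions if $p\le3$, or if the field is compactly supported and vanishes on the axis like $r^{1/3}$. For every $p>3$ and every $\alpha<\frac13$, there are arbitrarily small data with a $C^\alpha$ magnetic field whose solution blows up in finite time.
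\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{mhd}\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=B\cdot\nabla B,\\
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\\
\dv u=\dv B=0,\qquad (u,B)|_{t=0}=(u_0,B_0),
\end{cases}\end{equation}
on $\R^+\times\R^3$. It describes a viscous, perfectly conducting fluid with velocity $u$, magnetic field $B$ and pressure $P$.

Fefferman et al.\ \cite{F} solved \eqref{mhd} locally in time in $H^s$, $s>\frac32$, and Chemin et al.\ \cite{C} did so in $\mathfrak B^{1/2}_{2,1}\times\mathfrak B^{3/2}_{2,1}$. Li, Tan and Yin \cite[Theorem 1.1]{LTY} proved that for $1\le p\le6$, divergence-free data in $\Bs^{3/p-1}_{p,1}\times\Bs^{3/p}_{p,1}$ generate a unique local solution in
\[
E^p_T=\Big(\mathcal C([0,T];\Bs^{\frac3p-1}_{p,1})\cap L^1_T(\Bs^{\frac3p+1}_{p,1})\Big)\times\mathcal C([0,T];\Bs^{\frac3p}_{p,1}).
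\]
We denote its maximal existence time by $T^*$. Continuous dependence was obtained in \cite{YLY}, and norm inflation in the neighbouring spaces in \cite{CNY,BGG}.

These results do not say whether $T^*=\infty$. For large data, the main positive result concerns axisymmetric fields of the form
\begin{equation}\label{form}
u=u^r(t,r,z)e_r+u^z(t,r,z)e_3,\qquad B=\Pi(t,r,z)\,x^\perp,
\end{equation}
where $x_h=(x_1,x_2,0)$, $x^\perp=(-x_2,x_1,0)$, $r=|x_h|$ and $z=x_3$. Lei \cite{L} proved global regularity for $(u_0,B_0)\in H^2$ with $\Pi_0\in L^\infty$, and Ai and Li \cite{AL} weakened his assumptions. In the spaces of \cite{LTY}, however, $\Pi_0$ may be very singular on the axis. Our aim is to find out where global existence stops.

By uniqueness and the symmetries of \eqref{mhd}, the form \eqref{form} is preserved. Put $\rho=\Pi^2$. Then $B\cdot\nabla B=\dv(\rho\,x^\perp\otimes x^\perp)=-\rho x_h$, so \eqref{mhd} becomes
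\begin{equation}\label{red}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=-\rho x_h,\qquad\partial_t\Pi+u\cdot\nabla\Pi=0,\qquad\dv u=0.
\end{equation}
Thus $\rho$ behaves like a transported density which is attracted to the axis.

We prove the following.

\begin{theo}\label{main}
Consider divergence-free data of the form \eqref{form} with $u_0\in L^2\cap\Bs^{\frac3p-1}_{p,1}$ and $B_0\in L^2\cap\Bs^{\frac3p}_{p,1}$, where $p\in[1,6]$.

\medskip
(a) Global existence: We have $T^*=\infty$ if $p\le3$, and also if $B_0$ has compact support and $|B_0|\le Cr^{1/3}$.

\medskip
(b) Blow-up: Let $p>3$, $\frac1p<\alpha<\frac13$ and $\varepsilon>0$. There are such data, with $B_0$ compactly supported and
\[
\|u_0\|_{\Bs^{\frac3p-1}_{p,1}}+\|B_0\|_{\Bs^{\frac3p}_{p,1}}\le\varepsilon,\qquad|B_0|+r|\nabla B_0|\le\varepsilon r^\alpha,
\]
for which $T^*<\infty$. Moreover, $\limsup_{t\to T^*}\|B(t)\|_{L^\infty}=\infty$, and for $t$ near $T^*$,
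\[
\frac{c}{T^*-t}\le\|\nabla u(t)\|_{L^\infty}\le\frac{C}{T^*-t}.
\]
\end{theo}

\begin{rema}
The field in (b) belongs to $C^\alpha$, while every $C^{1/3}$ field of the form \eqref{form} satisfies $|B_0|\le Cr^{1/3}$. So the Besov index $3$ and the H\"older exponent $\frac13$ are both sharp, and both endpoints are on the side of global existence. In particular, the solutions of \cite{F,C} of the form \eqref{form} are global, whereas the range $3<p\le6$ of \cite{LTY} contains singular solutions.
\end{rema}

\begin{rema}
The same exponent $\frac13$ is the threshold for the vorticity of swirl-free axisymmetric Euler flows. See \cite{D,E}, and see \cite{BC} for an account of the recent sharp results of Shkoller, Chen, Shao--Wei--Zhang, Shao--Wei--Zhang--Zhang and Bang--Cheskidov. The idea of letting large rings strain smaller ones, and of fixing the data by transport backward in time, is taken from C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}; see also \cite{BC}. For \eqref{red}, the strain kernel changes sign, and a ring passing the origin has the wrong net effect. We overcome this by driving the flow with deficits of $\rho$ inside a strong but stable background.
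\end{rema}

\begin{rema}
We do not settle whether \eqref{mhd} can blow up from smooth data. By (a), this is impossible in the class \eqref{form}, even for $H^s$ data with $s>\frac32$.
\end{rema}

Section 2 collects some estimates in Besov spaces and for axisymmetric fields. Part (a) is proved in Section 3 and part (b) in Section 4.

\medskip
\noindent\textbf{Notations.} We write $\|\cdot\|_q$ and $\|\cdot\|_{q,m}$ for the norms of $L^q$ and of the Lorentz space $L^{q,m}$ on $\R^3$, and $[\,\cdot\,]_{1/2}$ for the H\"older seminorm of order $\frac12$. The Leray projector is $\mathbb P$, the flow of $u$ is $X(t,y)$, and $D=\mathrm{diag}(1,1,-2)$.

\section{Littlewood-Paley analysis and axisymmetric estimates}

Let $\dot\Delta_j$ be homogeneous dyadic blocks with radial symbols. We use the norms
\[
\|f\|_{\Bs^s_{p,1}}=\sum_{j\in\mathbb Z}2^{js}\|\dot\Delta_jf\|_p,\qquad\|f\|_{\tilde L^\infty_T(\Bs^s_{p,1})}=\sum_{j\in\mathbb Z}2^{js}\sup_{t\le T}\|\dot\Delta_jf(t)\|_p,
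\]
and refer to \cite{BCD} for Bernstein's inequalities, Bony's decomposition and the heat estimates in these spaces. We begin with two properties of the solutions of \cite{LTY}.

\begin{lemm}\label{cont}
Let $1\le p\le6$ and $T<T^*$.

(i) If $u_0,B_0\in L^2$, then $u\in L^\infty_T(L^2)\cap L^2_T(H^1)$, $B\in L^\infty_T(L^2)$, and the energy equality holds. Any solution $(\tilde u,\tilde B)$ in this energy class with the same data and with bounded gradient coincides with $(u,B)$.

(ii) The norms of $u$ in $\tilde L^\infty_T(\Bs^{3/p-1}_{p,1})\cap L^1_T(\Bs^{3/p+1}_{p,1})$ and of $B$ in $\tilde L^\infty_T(\Bs^{3/p}_{p,1})$ are bounded in terms of $T$, the norms of the data and $\int_0^T(\|\nabla u\|_\infty+\|u\|_\infty^2)\dd t$. If $T^*<\infty$, this integral diverges as $T\to T^*$.
\end{lemm}

\begin{proof}
Put $s=3/p$.

(i) The formula $B(t,X)=\nabla X\,B_0$ gives $B\in L^\infty_T(L^2\cap L^\infty)$. Write $u=g+\mathcal Lu$, where $\mathcal Lv=-\int_0^te^{(t-t')\Delta}\mathbb P\dv(v\otimes u)\dd t'$. The term $g$ lies in $L^2_T(\Bs^s_{p,1})$ and in the energy space. On an interval where $\|u\|_{L^2(\Bs^s_{p,1})}$ is small, $\mathcal L$ is a contraction in both spaces. So $u=\sum_n\mathcal L^ng$ has finite energy, and the energy equality follows as usual. In the $L^2$ estimate for $(u-\tilde u,B-\tilde B)$, the two terms containing $B\cdot\nabla$ cancel. The others are controlled by $\|\nabla(\tilde u,\tilde B)\|_\infty$.

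(ii) The same formula bounds $\|B\|_\infty$. Since $\dv u=0$, Bony's decomposition gives
\[
\sum_j2^{js}\|[\dot\Delta_j,u\cdot\nabla]B\|_p+\|B\cdot\nabla u\|_{\Bs^s_{p,1}}\le C\big(\|\nabla u\|_\infty\|B\|_{\Bs^s_{p,1}}+\|B\|_\infty\|u\|_{\Bs^{s+1}_{p,1}}\big).
\]
We also have $\|f\otimes f\|_{\Bs^s_{p,1}}\le C\|f\|_\infty\|f\|_{\Bs^s_{p,1}}$ and $\|u\|^2_{\Bs^s_{p,1}}\le C\|u\|_{\Bs^{s-1}_{p,1}}\|u\|_{\Bs^{s+1}_{p,1}}$. Hence the norms $U(t)$ of $u$ and $Y(t)$ of $B$ on $[0,t]$ satisfy
\[
U(t)\le C+C\int_0^t(\|u\|^2_\infty U+Y)\dd t',\qquad Y(t)\le C+CU(t)+C\int_0^t\|\nabla u\|_\infty Y\dd t'.
\]
Gronwall's lemma bounds them. If they stay bounded up to $T^*<\infty$, then each dyadic block converges as $t\to T^*$, and the tails are uniformly small. So $(u,B)(t)$ converges in the space of data, and the solution can be restarted.
\end{proof}

Next we measure the size of $B_0$ at each distance from the axis.

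\begin{lemm}\label{dyad}
For $B_0=\Pi_0x^\perp$ axisymmetric and $j\in\mathbb Z$, let $b_j=\sup|B_0|^2$ and $c_j=\|\Pi_0^2\|_{3/2}$, both taken over $\{2^j\le r<2^{j+1}\}$. Then
\[
\sum_jb_j^{1/2}\le C\|B_0\|_{\Bs^{3/p}_{p,1}}\quad(p<\infty),\qquad\sum_jc_j^{1/2}\le C\|B_0\|_{\Bs^{3/p}_{p,1}}\quad(p\le3).
\]
\end{lemm}

\begin{proof}
Let $g=\dot\Delta_kB_0$ and $\epsilon_k=2^{3k/p}\|g\|_p$. The field $g$ is axisymmetric and vanishes on the axis, so $|g|\le C2^kr\epsilon_k$. Write $g$ as its convolution with a Schwartz kernel at scale $2^{-k}$, and average the modulus of the kernel over rotations. The average has $L^1$ norm at most $C$ and is bounded by $C2^{3k}(2^kr)^{-1}$. Hence $|g|\le C(2^kr)^{-1/p}\epsilon_k$. These two bounds give the first inequality.

For the second we may take $p=3$. On $\{r\sim2^j\}$ we have $\|g/r\|_3\le2^{-j-k}\epsilon_k$. We also have $|g|/r\le\sup_{x_h}|\nabla g|$, so Bernstein's inequality in $x_h$ gives $\|g/r\|_3\le C2^{2(j+k)/3}\epsilon_k$. It remains to sum over $j$ and $k$.
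\end{proof}

The following is the cancellation found by Shirota and Yanagisawa \cite{SY} for the Biot--Savart law.

\begin{lemm}\label{sym}
Let $h\ge0$ and $n\ge2$. Suppose that convolution with a matrix kernel $\mathcal K$ commutes with rotations about the axis, and that $|\nabla^i\mathcal K(x)|\le(|x|+h)^{-n-i}$ for $i=0,1$. If $g$ is an axisymmetric field with $|g|\le r\varrho$, then
\[
|(\mathcal K*g)_h(x)|\le C|x_h|\int\frac{\varrho(y)}{(|x-y|+h)^n}\dd y.
\]
\end{lemm}

\begin{proof}
The region $|y_h|\le3|x_h|$ is estimated directly. By symmetry, the contribution of the region $|y_h|>3|x_h|$ has no horizontal part at the point $(0,0,x_3)$. Subtract this value and use the mean value theorem, noting that $|y_h|\le2|x-y|$ there.
\end{proof}

Finally, let $\cG(x)=\frac1{8\pi}(I/|x|+x\otimes x/|x|^3)$ be the Stokes kernel. For an axisymmetric density $\varrho$, put
\[
\cS[\varrho]=-\cG*(\varrho x_h).
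\]
Away from the axis and the plane $z=0$ we use the coordinates
\[
\lambda=(r^2|z|)^{1/3},\qquad\varphi=\tfrac13\log(r/|z|).
\]
Thus $r=\lambda e^\varphi$, $|z|=\lambda e^{-2\varphi}$ and $\lambda e^{|\varphi|}\le|x|\le2\lambda e^{2|\varphi|}$. The flow of the field $Dx$ preserves $\lambda$ and translates $\varphi$.

\begin{lemm}\label{stokes}
(i) For $q\in\{2,12\}$ and $\frac1{q_*}=\frac1q+\frac13$, we have $\|\cS[\varrho]\|_q\le C\|r^2\varrho\|_{q_*}$. Also $[\nabla\cS[\varrho]]_{1/2}\le C\|r\varrho\|_6$.

(ii) If $g$ is supported in $\{r\le R\}$, then $\|\nabla\cG*g\|_\infty\le CR\|g\|_\infty$.

(iii) If $\varrho$ is even in $z$ and vanishes near the origin, then
\[
\nabla\cS[\varrho](0)=-\Big(\int_0^\infty\!\!\int_\R\varrho\,K(\varphi)\,\lambda\dd\varphi\dd\lambda\Big)D,
\]
where $|K(\varphi)|\le Ce^{-|\varphi|}$ and $c_0:=\int_\R K\dd\varphi>0$.
\end{lemm}

\begin{proof}
For (i), use $-\varrho x_h=\dv(\varrho\,x^\perp\otimes x^\perp)$ and the Hardy--Littlewood--Sobolev, Calder\'on--Zygmund and Morrey inequalities. Part (ii) follows from $\int_{\{r\le R\}}|x-y|^{-2}\dd y\le CR$.

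In (iii), symmetry shows that the matrix is a multiple of $D$. Direct differentiation gives
\[
\partial_3\cS[\varrho]^3(0)=\frac1{8\pi}\int\varrho\,\frac{r^2(r^2-2z^2)}{|y|^5}\dd y.
\]
On each half space, $\dd y=6\pi\lambda^2\dd\lambda\dd\varphi$. This yields the formula with $K=-\frac14e^{2\varphi}\gamma'$, where $\gamma(\varphi)=(e^{2\varphi}+e^{-4\varphi})^{-3/2}$. Integration by parts gives $c_0=\frac12\int e^{2\varphi}\gamma\dd\varphi>0$.
\end{proof}

\section{Global existence}

We prove Theorem \ref{main}(a) in four steps. Suppose that $T^*<\infty$. Constants in this section may depend on the data and on $T^*$. Put
\[
\Lambda(t)=\exp\int_0^t\|u^r/r\|_\infty\dd t'.
\]
Up to time $t$, the distance of a particle from the axis changes by a factor at most $\Lambda(t)$. In particular $\|B(t)\|_{q}\le\Lambda(t)\|B_0\|_q$. The point of the proof is that the strain produced by the Lorentz force is only logarithmic in $\Lambda$.

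\medskip
\noindent\textbf{Step 1: A decomposition of the velocity.} In both cases of the theorem, $\rho_0\in L^{3/2,\infty}$; for $p\le3$ this follows from Lemma \ref{dyad}. This norm is conserved. Therefore
\begin{equation}\label{force}
\|\rho x_h\|_2\le C\|B\|_{6,2}\|\Pi\|_{3,\infty}\le C\Lambda(t).
\end{equation}
As $u\in L^2_T(L^\infty)$ for $T<T^*$, the standard $H^1$ estimate gives $u\in L^2_{\rm loc}((0,T^*);H^2)$. The hypotheses are preserved in time, so we may shift the initial time and assume $u_0\in H^2$.

For $T<T^*$ we then have $u\cdot\nabla u\in L^4_T(L^2)$. Maximal regularity gives $u\in L^4_T(H^2)$, and so $u\cdot\nabla u\in L^2_T(H^1)$. Write
\[
u=v+w,\qquad v=-\int_0^te^{(t-t')\Delta}\mathbb P(\rho x_h)\dd t'.
\]
Then $w$ solves the Stokes system with datum $u_0$ and force $-u\cdot\nabla u$. Hence $w\in\mathcal C([0,T];H^2)\cap L^2_T(H^3)$. Define $\Omega_v$ and $\Omega_w$ by $\nabla\times v=\Omega_vx^\perp$ and $\nabla\times w=\Omega_wx^\perp$.

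\medskip
\noindent\textbf{Step 2: Estimates of the linear part.} Put $h=\sqrt{t-t'}$. The $i$-th derivatives of the kernel of $e^{(t-t')\Delta}\mathbb P$ are bounded by $C(|x|+h)^{-3-i}$. By Lemma \ref{sym},
\begin{equation}\label{kern}
\Big|\frac{v^r}r\Big|\le C\int_0^t\!\!\int\frac{\rho(t',y)\dd y\dd t'}{(|x-y|+h)^3},\qquad|\Omega_v|\le C\int_0^t\!\!\int\frac{\rho(t',y)\dd y\dd t'}{(|x-y|+h)^4}.
\end{equation}
We claim that, with $\Lambda=\Lambda(t)$,
\begin{equation}\label{lin}
\|v^r/r\|_\infty\le C(1+\log\Lambda),\qquad\|\Omega_v\|_{3,\infty}\le C,\qquad\|\nabla v\|_\infty\le C\Lambda^2.
\end{equation}

Let $\rho^j$ be the part of $\rho$ which starts in $\{\ell\le r<2\ell\}$, where $\ell=2^j$. It is bounded by $b_j\ell^{-2}$, has $L^{3/2}$ norm $c_j$, and is supported in $\{r\le2\Lambda\ell\}$. By H\"older's inequality,
\[
\int\frac{\rho^j\dd y}{(|x-y|+h)^3}\le C\begin{cases}\ell^{-2}\big(b_j\log(2\ell/h)+c_j\big),&h\le\ell,\\ c_jh^{-2},&\ell\le h\le\Lambda\ell,\\ c_jh^{-2}(\Lambda\ell/h)^{2/3},&h\ge\Lambda\ell.\end{cases}
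\]
The integral against $\dd t'=2h\dd h$ is at most $C(b_j+c_j+c_j\log\Lambda)$. For $p\le3$, Lemma \ref{dyad} now gives the first bound in \eqref{lin}.

If instead $|B_0|\le Cr^{1/3}$, then $\rho\le C(\Lambda/r)^{4/3}$. Together with the $L^{3/2,\infty}$ bound, this shows that the first spatial integral in \eqref{kern} is at most $C\min\{h^{-2},\Lambda^{4/3}h^{-4/3}\}$. This gives the same conclusion.

For the second bound we use Meyer's splitting \cite{M}. The second spatial integral in \eqref{kern} has $L^\infty$ norm at most $Ch^{-3}$ and $L^2$ norm at most $Ch^{-3/2}$. Split the time integral at $h=\ell$. The two pieces are bounded by $C/\ell$ in $L^\infty$ and by $C\ell^{1/2}$ in $L^2$. Hence $|\{|\Omega_v|>2C/\ell\}|\le C\ell^3$ for every $\ell>0$.

Finally, $r\rho^j\le2\Lambda b_j/\ell$ and $\int_0^\infty\int_{\{r\le R\}}(|x-y|+h)^{-4}\dd y\,h\dd h\le CR$. So $\|\nabla v\|_\infty\le C\Lambda^2\sum_jb_j$, which proves \eqref{lin}.

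\medskip
\noindent\textbf{Step 3: The bound on $\Lambda$.} The function $\Omega_w$ satisfies
\[
\partial_t\Omega_w-\Big(\Delta+\frac2r\partial_r\Big)\Omega_w=-u\cdot\nabla(\Omega_v+\Omega_w).
\]
We test this equation with $\Omega_w$. By the regularity in Step 1, this is justified by first mollifying $u$ in the force $-u\cdot\nabla u$. The term $\frac2r\partial_r$ gives a boundary term of the good sign. Using \eqref{lin} and $\|u\|_{6,2}\le C\|\nabla u\|_2$, we get
\[
\frac{\dd}{\dd t}\|\Omega_w\|_2^2+\|\nabla\Omega_w\|_2^2\le\|u\,\Omega_v\|_2^2\le C\|\nabla u\|_2^2.
\]
The right side is integrable on $(0,T^*)$ by the energy equality. Applying Lemma \ref{sym} to the Biot--Savart law, we find
\[
\|w^r/r\|_\infty\le C\||x|^{-2}*|\Omega_w|\|_\infty\le C\|\Omega_w\|_2^{1/2}\|\nabla\Omega_w\|_2^{1/2}\in L^1(0,T^*).
\]
Since $(\log\Lambda)'\le C(1+\log\Lambda)+\|w^r/r\|_\infty$, the function $\Lambda$ is bounded on $[0,T^*)$.

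\medskip
\noindent\textbf{Step 4: Continuation.} The vorticity $\omega$ of $u$ obeys
\[
\frac{\dd}{\dd t}\|\omega\|_2^2+\|\nabla\omega\|_2^2\le2\|u^r/r\|_\infty\|\omega\|_2^2+\|\rho x_h\|_2^2.
\]
By \eqref{force} and Step 3, $u\in L^\infty_{T^*}(H^1)\cap L^2_{T^*}(H^2)$. Hence $u\in L^2_{T^*}(L^\infty)$ and $u\cdot\nabla u\in L^1_{T^*}(H^1)$. The bound $\|\nabla e^{t\Delta}g\|_\infty\le Ct^{-3/4}\|g\|_{H^1}$ then gives $\nabla w\in L^1_{T^*}(L^\infty)$. Together with \eqref{lin}, this contradicts Lemma \ref{cont}(ii). Part (a) is proved.

\section{Finite time blow-up}

We look for a velocity which is close to $aDx$ at every scale, with a rate $a>0$ that increases towards the origin. By Lemma \ref{stokes}(iii), a density spread along the streamlines of this flow lowers $a$. A \emph{deficit} of density raises it.

We therefore use a sequence of layers. Each consists of a slender ellipsoid of high, constant density, which we call a plateau, and of holes carved in it. The force of the plateau is large, but it is nearly a gradient and it is stable. The holes multiply the strain by a large factor. In the resulting fast core, the next layer is compressed by much more than the losses incurred in one layer, and this is why the exponent approaches $\frac13$.

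We prescribe the density of each hole particle at the moment when it passes the origin. The flow is then found by a degree argument. The proof of Theorem \ref{main}(b) takes seven steps.

\medskip
\noindent\textbf{Step 1: The target flow.} Two absolute constants $1\le C_1\le C_2$ will be fixed in Step 6. The letter $C$ denotes absolute constants independent of them. We choose, in this order, $k\ge10^5$ large, $\eta$ small, $M$ large and $s_0$ small. In particular $\eta':=10C_2\eta\le10^{-4}$. Put
\begin{gather*}
F=e^M,\qquad G=e^{\eta M},\qquad s_n=s_0F^{-kn}\quad(n\ge-1),\\
\vt_n(t)=G^n(1-t)/M,\qquad t_n=\max\{0,1-200MG^{-n}\},\qquad J_n=[t_n,1].
\end{gather*}
Thus $0=t_0<t_1<\cdots$ and $s_{-1}\le1$.

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Fix an integer $N$; all layers below have indices $0\le n\le N$. For $t\in[0,1]$ and $s>0$, define
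\[
A(t,s)=\prod_{n=0}^NG^{\zeta(2-\vt_n(t))\,\zeta(M^{-1}\log(s_n/s))},\qquad\mu_n=\eta\,\zeta(2-\vt_n)\,\zeta'\big(M^{-1}\log(s_n/s)\big).
\]
Then $-s\partial_sA=A\sum_n\mu_n$. The $n$-th factor is switched on while $2\ge\vt_n\ge1$, and it rises across $s_n\ge s\ge s_n/F$. Hence, for $t\in J_n$,
\begin{equation}\label{A1}
A\ge G^n\ \text{ if }s\le s_{n-1}/F,\qquad A\le G^n\ \text{ if }s\ge s_n\text{ or }\vt_n\ge2.
\end{equation}
Since $|\vt_n'|=G^n/M$, we also have
\begin{equation}\label{A2}
|s\partial_s\log A|+\frac{|\partial_t\log A|}A\le C\eta,\qquad|s\partial_s\mu_n|+\frac{|\partial_t\mu_n|}A\le\frac{C\eta}M.
\end{equation}
When no argument is shown, $A$ means $A(t,|x|)$.

Let $Z$ be the Banach space of divergence-free, axisymmetric, swirl-free fields, with $u^r$ even and $u^z$ odd in $z$, such that $\nabla u\in\mathcal C([0,1];\mathcal C_b)$. Its norm is $\sup|\nabla u|$. Let $\mathcal U\subset Z$ be the bounded, open, convex set defined by
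\begin{equation}\label{adm}
\sup\frac{|2u^r/r+u^z/z|}{A}<C_1\eta,\qquad\sup\frac{|\nabla u-(A-1)D|}A<C_2\eta.
\end{equation}

We shall use the following observation. Suppose that $U\in Z$ and that, for all $s'\le s$,
\begin{equation}\label{crit}
|\nabla U-b(t,|x|)D|\le C\eta A,\qquad|b(t,s')-b(t,s)|\le C\eta A(t,s')\log(2s/s').
\end{equation}
Then $|2U^r/r+U^z/z|\le C\eta A$. Indeed, $U^r/r$ is an entry of $\nabla U$ in the cylindrical frame, $U^z/z=\int_0^1\partial_zU^z(r,\kappa z)\dd\kappa$, and $A(t,\kappa s)\le\kappa^{-C\eta}A(t,s)$.

The target field
\[
\bar u=-\nabla\times\big((A-1)z\,x^\perp\big)
\]
satisfies \eqref{crit} with $b=A-1$. So $\bar u\in\mathcal U$ if $C_1$ and $C_2$ are large enough.

\medskip
\noindent\textbf{Step 2: The densities.} Let $u\in\overline{\mathcal U}$. Along its trajectories,
\begin{equation}\label{traj}
\begin{gathered}
\Big|\frac{\dd}{\dd t}\log r-(A-1)\Big|+\Big|\frac{\dd}{\dd t}\log|z|+2(A-1)\Big|\le\eta'A,\\
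\Big|\frac{\dd}{\dd t}\log\lambda\Big|\le C_1\eta A,\qquad\frac{\dd}{\dd t}(\varphi+t)\ge\frac A2.
\end{gathered}
\end{equation}

Put $h_n=F^3G^ns_n^{-2}$ and $\Phi(q)=\zeta(2-2q)^2$. The \emph{plateau} $\rho_n$ is the function transported by $u$ on $[0,1]$ such that
\[
\rho_n(t_n)=h_n\Phi\Big(\frac{r^2}{R_n^2}+\frac{z^2}{L_n^2}\Big),\qquad R_n=s_nF^{100-\vt_n(t_n)},\quad L_n=s_nF^{1000+2\vt_n(t_n)}.
\]

To define the \emph{holes} $\sigma_n$, put
\[
\bar\sigma_n(t,\lambda)=\frac{\mu_n(t,\lambda)A(t,\lambda)}{c_0\lambda^2},\qquad g_n(t,x)=\bar\sigma_n(t,\lambda)\,\zeta(2-2|\varphi|/M).
\]
Note that $0\le g_n\le h_n/2$. By \eqref{traj}, on each trajectory off the axis and the plane $z=0$, there is a unique time $t^*\in[0,1]$ at which $|\varphi+t|$ is smallest. We let $\sigma_n$ be constant on this trajectory and equal to $g_n(t^*,X(t^*))$. On the axis and the plane we set $\sigma_n=0$. Finally, put
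\[
\rho=\sum_n(\rho_n-\sigma_n).
\]
All these functions are transported by $u$.

\medskip
\noindent\textbf{Step 3: Location of the layers.} Let $t\in J_n$ and $\vt=\vt_n(t)\le200$. We claim that
\begin{equation}\label{supp}
\begin{aligned}
\operatorname{supp}\rho_n(t)&\subset\mathcal C_n(t):=\{r\le s_nF^{101-\vt},\ |z|\le s_nF^{1001+2\vt}\},\\
\operatorname{supp}\sigma_n(t)&\subset\{r\le s_nF^{4-\vt},\ |z|\le s_nF^{3+2\vt}\}.
\end{aligned}
\end{equation}
For $\rho_n$ we integrate \eqref{traj} forward from $t_n$. For $\sigma_n$ we integrate in both directions from $t^*$, where $\vt_n\le2$, $r\le s_nF$ and $|z|\le s_nF^2$. By \eqref{A1}, the rate $A$ is at least $G^n$ in these regions. It equals $G^n$ whenever $|x|\ge s_n$ or $\vt\ge2$. The rate $G^n$ changes $r$ by the factor $F$ per unit of $\vt$. The error terms in \eqref{traj} cost less than a factor $F$ in total. This proves \eqref{supp}.

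Taking $t=t_n$ in \eqref{supp}, we see that $\rho_n=h_n$ on the support of $\sigma_n$. Hence
\begin{equation}\label{pos}
\tfrac12\rho_n\le\rho_n-\sigma_n\le\rho_n.
\end{equation}

We next go backward in time. Let $\mathcal B_n=\{|x|\le s_nF^{1402}\}$, which contains $\mathcal C_n(t)$. Consider a trajectory which is in $\mathcal B_m$ at time $t_m$, with $m\ge1$. By \eqref{A1} and \eqref{traj}, it stays in $\mathcal B_{m-1}$ on $[t_{m-1},t_m]$. We claim that along it
\[
\int_{t_{m-1}}^{t_m}A\dd t\ge(\tfrac12-\eta')(k-1403)M.
\]
If the trajectory reaches $|x|=s_{m-1}/F$, this follows from $\frac{\dd}{\dd t}\log|x|\ge-(2+\eta')A$. If it does not, then $A\ge G^m$ during a time at least $G^{1-m}/2$, and $G/2\ge kM$ for large $M$.

Put $k'=(1-\eta')(\frac12-\eta')(k-1403)$. Iterating and using \eqref{traj}, we obtain
\begin{align}
\operatorname{supp}\rho_n(t)&\subset\mathcal B_m\cap\{r\le3s_nF^{-100-(n-m-1)k'}\}\quad\text{for }t\in[t_m,t_{m+1}],\ m<n,\label{back}\\
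\operatorname{supp}\rho_n(0)&\subset\{r\le r_n\},\qquad r_n:=3s_nF^{100-nk'}.\label{init}
\end{align}
At all times, the support of $\rho_n$ lies in $\mathcal B_0\cap\{r\le s_nF^{101}\}$ and has volume at most $Cs_n^3F^{1200}$. Therefore, for $1\le q\le\infty$,
\begin{equation}\label{Lq}
\|r\rho_n\|_q\le CF^{104+1200/q}G^ns_n^{3/q-1}.
\end{equation}

\medskip
\noindent\textbf{Step 4: The fixed point problem.} Let $f=-\rho x_h$ and $V=\cS[\rho]$. By \eqref{Lq}, the norms of $f$ in $L^1\cap L^{12/5}$ are at most $\delta:=CF^{1304}s_0^{1/4}$, uniformly in $t$, $u$ and $N$. We take $s_0$ so small that $\delta$ is as small as needed below.

By Lemma \ref{stokes}(i) and the Hardy--Littlewood--Sobolev inequality, $V$ is bounded by $C\delta$ in $H^1\cap W^{1,12}$. Next, $|u|\le CA|x|\le C$ on $\mathcal B_0$, and
\[
\partial_tf=-\dv(f\otimes u)-\frac{u^r}r\rho x_h.
\]
The same inequalities give $\|\partial_tV\|_2+\|\partial_tV\|_{12}\le C\delta$. Consider the equation
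\[
w=-\int_0^te^{(t-t')\Delta}\mathbb P\big(\partial_tV+(V+w)\cdot\nabla(V+w)\big)\dd t'.
\]
Since $[\nabla e^{t\Delta}g]_{1/2}\le Ct^{-7/8}\|g\|_{12}$, the contraction principle gives a solution on $[0,1]$ with
\begin{equation}\label{w}
\|w\|_{H^1\cap W^{1,12}}+\|\nabla w\|_\infty+[\nabla w]_{1/2}\le C\delta\le\eta.
\end{equation}
Then $\mathcal T(u):=V+w$ solves the Navier--Stokes equations with force $f$ and initial value $V(0)$.

For fixed $N$, the forces $f$ are supported in $\mathcal B_0$ and uniformly Lipschitz in $(t,x)$. They depend continuously on $u$, because the flow and $t^*$ do. The usual difference estimate shows that $\mathcal T(u)\in Z$ is Lipschitz as a function of $f$ in the supremum norm. So $\mathcal T:\overline{\mathcal U}\to Z$ is continuous and compact.

Suppose now that
\begin{equation}\label{hom}
u\in\overline{\mathcal U},\qquad u=\tau\mathcal T(u)+(1-\tau)\bar u\quad\text{for some }\tau\in[0,1].
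\end{equation}
In Steps 5 and 6 we show that $\mathcal T(u)\in\mathcal U$. By convexity, $u\notin\partial\mathcal U$. The homotopy invariance of the Leray--Schauder degree \cite[Chapter 2]{De} then gives a fixed point of $\mathcal T$ in $\mathcal U$.

\medskip
\noindent\textbf{Step 5: The plateaus produce almost no strain.} Assume \eqref{hom}, and put $\ell_n=s_nF^{k/2}$. We prove that for $t\in J_n$,
\begin{equation}\label{plat}
|\nabla\cS[\rho_n](x)|\le F^{-1}G^n\min\{1,\ell_n^2/|x|^2\}.
\end{equation}
For $|x|\ge\ell_n$ this follows from \eqref{supp} and \eqref{Lq} with $q=1$. For the uniform bound, we compare $\rho_n$ with an ellipsoid moved by the ambient strain.

\smallskip
\emph{The ambient strain.} Let $\bar u_n$ be defined like $\bar u$, keeping only the factors of $A$ with index less than $n$. Put
\[
u^o=\tau\Big(w+\sum_{j<n}\cS[\rho_j-\sigma_j]\Big)+(1-\tau)\bar u_n,\qquad\nabla u^o(t,0)=a(t)D.
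\]
The field $\bar u_n$ is linear on $\{|x|\le\ell_n\}$. By Lemma \ref{stokes}(i), \eqref{Lq} with $q=6$, and \eqref{w},
\begin{equation}\label{outer}
|\nabla u^o-aD|\le G^nF^{305-k/4}\qquad\text{for }|x|\le\ell_n.
\end{equation}
The layers with $j\ge n$ lie in $\mathcal B_n$. By \eqref{Lq} with $q=1$, they contribute at most $G^nF^{1305-k}\ell_n$ to the velocity at the point $(\ell_n,0,0)$. Evaluating \eqref{adm} there, we get $|a-G^n+1|\le\eta'G^n$.

Define
\[
R=R_ne^{\int_{t_n}^ta},\qquad L=L_ne^{-2\int_{t_n}^ta},\qquad q=\frac{r^2}{R^2}+\frac{z^2}{L^2},\qquad\bar\rho=h_n\Phi(q).
\]
Then $q$ is transported by $aDx$. The lengths $R$ and $L$ are within a factor $F$ of $s_nF^{100-\vt}$ and $s_nF^{1000+2\vt}$. So $\rho_n$ and $\bar\rho$ are both supported in $\mathcal C=\mathcal C_n(t)$, and
\begin{equation}\label{geom}
|\mathcal C|\le Cs_n^3F^{1203},\qquad q\le2F^4\ \text{ and }\ |\nabla q|\le Cs_n^{-1}F^{\vt-97}\ \text{ on }\mathcal C.
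\end{equation}

\smallskip
\emph{The relative energy.} We use an energy--Casimir functional in the manner of Arnold \cite{AK}. Let $\xi=\rho_n-\bar\rho$ and $\mathcal E=\int\xi q\dd x$. Write $\rho_n=h_n\Phi(q_0)$, where $q_0$ is transported by $u$ and equals $q$ at time $t_n$. The functions $q_0$ and $q$ are equimeasurable, and $\Phi$ is Lipschitz and nonincreasing. Therefore
\begin{equation}\label{coer}
\mathcal E=h_n\int\!\!\int_{q_0}^{q}\big(\Phi(q_0)-\Phi(q')\big)\dd q'\dd x\ge\frac{\|\xi\|_2^2}{Ch_n}.
\end{equation}
Since $\bar\rho\nabla q$ is a gradient,
\[
\mathcal E'=\int\xi\,(u-aDx)\cdot\nabla q\dd x.
\]

Now $x_h=\frac12R^2\nabla q-R^2L^{-2}ze_3$. So \eqref{hom} gives $u-aDx=\tau v+U_1+U_2$, where
\begin{align*}
v&=-\tfrac12R^2\,\cG*(\xi\nabla q),\qquad U_1=u^o-aDx+\tau\,\cG*(\rho_nR^2L^{-2}ze_3),\\
U_2&=\tau\Big(\sum_{j>n}\cS[\rho_j-\sigma_j]-\cS[\sigma_n]\Big)+(1-\tau)(\bar u-\bar u_n).
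\end{align*}
The large term has the good sign:
\[
\int\xi\,v\cdot\nabla q\dd x=-2R^{-2}\|\nabla v\|_2^2\le0.
\]

On $\mathcal C$ we have $R^2L^{-2}|z|\le s_nF^{-795}$. Lemma \ref{stokes}(ii) and \eqref{outer} give $|\nabla U_1|\le CG^nF^{-691}$ on $\mathcal C$. By symmetry, $|U_1\cdot\nabla q|\le2q\sup_{\mathcal C}|\nabla U_1|$.

For $U_2$, Lemma \ref{stokes}(i) and \eqref{supp} give
\[
\|\cS[\sigma_n]\|_2\le C\|r^2\sigma_n\|_{6/5}\le CG^ns_n^{5/2}F^{21-2\vt}.
\]
Likewise $\|\cS[\rho_j-\sigma_j]\|_2\le CG^js_j^{5/2}F^{1205}$, and the sum over $j>n$ is smaller still. The field $\bar u-\bar u_n$ vanishes unless $|x|\le s_n$ and $\vt\le2$, and its $L^2$ norm is at most $CG^ns_n^{5/2}$.

Combining these bounds with \eqref{geom}, we obtain
\[
\mathcal E'\le CG^ns_n^{3/2}F^{-76}\|\xi\|_2.
\]
Since $\mathcal E(t_n)=0$ and $G^n|J_n|\le200M$, it follows from \eqref{coer} that
\begin{equation}\label{xi}
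\|\xi\|_2\le h_ns_n^{3/2}F^{-75}.
\end{equation}

\smallskip
\emph{The strain.} We have $\cS[\rho_n]=\cS[\xi]+\cG*(\bar\rho R^2L^{-2}ze_3)$. As above, the gradient of the last term is at most $CG^nF^{-691}$. Let $d$ be the distance from $(r,z)$ to $(|x_h|,x_3)$ in the meridian plane. Integration in the angle gives
\[
|\nabla\cS[\xi](x)|\le C\iint|\xi|\frac rd\dd r\dd z.
\]
The part $d\le s_nF^{-110}$ is at most $Ch_ns_n^2F^{-9}$. By the Cauchy--Schwarz inequality and \eqref{xi}, the rest is at most
\[
C\|\xi\|_2(s_nF^{101}M)^{1/2}\le h_ns_n^2F^{-20}.
\]
As $h_ns_n^2=F^3G^n$, this proves \eqref{plat}.

\smallskip
\emph{Summation over the layers.} For given $t$, let $m\le N$ be the last index with $t_m\le t$. For $n>m$, \eqref{back} and Lemma \ref{stokes}(ii) give
\[
|\nabla\cS[\rho_n-\sigma_n](x)|\le2^{m-n}F^{-1}G^m\min\{1,\ell_m^2/|x|^2\}.
\]
By \eqref{A1}, $\sum_{n\le m}G^n\min\{1,\ell_n^2/|x|^2\}\le CA(t,|x|)$. Together with \eqref{w} and \eqref{plat}, this shows that for large $M$,
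\begin{equation}\label{onlyholes}
|\nabla\mathcal T(u)-\nabla\cS[-\sigma]|\le2\eta A,\qquad\text{where }\sigma=\sum_{n\le m}\sigma_n.
\end{equation}

\medskip
\noindent\textbf{Step 6: The holes produce the target strain.} Consider the trajectory through $(t,y)$, and put $\Gamma=1+|\varphi(y)|$. Denote by a star the values on it at time $t^*$. By \eqref{traj},
\[
\Big|\int_t^{t^*}A\dd t'\Big|\le2\Gamma,\qquad|\varphi^*|\le\Gamma+1.
\]
We use \eqref{A2} along the trajectory, and also between the radii $|x|$ and $\lambda$ at its two ends. This gives
\[
\Big|\log\frac{\lambda^*}\lambda\Big|\le2C_1\eta\Gamma,\qquad\Big|\log\frac{A(t^*,\lambda^*)}{A(t,\lambda)}\Big|\le C\eta\Gamma,\qquad|\mu_n(t^*,\lambda^*)-\mu_n(t,\lambda)|\le\frac{C\eta\Gamma}M.
\]
The cutoff in $g_n$ differs from $1$ only when $\Gamma\ge M/2-1$. Each trajectory carries at most one $\sigma_n$. For small $\eta$ we conclude that
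\begin{align}
\sigma(t,y)&\le C\eta A(t,\lambda)\lambda^{-2}e^{\Gamma/20},\label{s1}\\
|\sigma_n(t,y)-\bar\sigma_n(t,\lambda)|&\le C\eta\big(C_1\mu_n(t,\lambda)+M^{-1}\big)A(t,\lambda)\lambda^{-2}e^{\Gamma/10}.\label{s2}
\end{align}
On the support of $\sigma_n(t)$ with $n\le m$, we have $e^{|\varphi|}\le|y|/\lambda\le F^{1403}e^{2C_1\eta\Gamma}$. So $\Gamma\le CM$ there. It follows that the left side of \eqref{s2} vanishes unless $\lambda\in I_n:=[s_n/F^2,s_nF]$.

By \eqref{s1} and \eqref{A2},
\[
r\sigma\le C\eta\,\frac{A(t,|y|)}{|y|}\Big(\frac{|y|}r\Big)^{1/2}\Big(\frac{|y|}{|z|}\Big)^{3/4}.
\]
Both angular singularities are locally integrable against $|x-y|^{-2}$, uniformly in $x$. Summing over dyadic shells, we get
\[
\int_{|y|\le2|x|}\frac{r\sigma\dd y}{|x-y|^2}+\int_{|y|\ge|x|}\frac{|x|\,r\sigma}{|y|^3}\dd y\le C\eta A(t,|x|).
\]
Define $b$ by $b(t,s)D=\nabla\cS[-\sigma\mathbf 1_{\{|y|\ge s\}}](0)$. The last estimate and \eqref{onlyholes} show that $\mathcal T(u)$ and $b$ satisfy \eqref{crit}, with an absolute constant. We now fix $C_1$ so large that $\mathcal T(u)$ and $\bar u$ satisfy the first inequality in \eqref{adm}.

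It remains to compare $b$ with $A-1$. By Lemma \ref{stokes}(iii),
\[
b(t,s)=\iint_{|y|\ge s}\sigma K(\varphi)\lambda\dd\varphi\dd\lambda.
\]
Recall that $\lambda\le|y|\le2\lambda e^{2|\varphi|}$. By \eqref{s1}, replacing the condition $|y|\ge s$ by $\lambda\ge s$ costs at most $C\eta A(t,s)$. If we then replace each $\sigma_n$ by $\bar\sigma_n$, we obtain exactly
\[
\int_s^\infty\sum_n\mu_nA\,\frac{\dd\lambda}\lambda=A(t,s)-1.
\]
By \eqref{s2}, the error in this replacement is at most
\[
C\eta\sum_{n\le m}\int_{I_n\cap[s,\infty)}\big(C_1\mu_n+M^{-1}\big)A\,\frac{\dd\lambda}\lambda\le CC_1\eta A(t,s).
\]
Here we used that $I_n$ has logarithmic length $3M$ and that $G^n\le A\le G^{n+1}$ on it.

Thus $|\nabla\mathcal T(u)-(A-1)D|\le CC_1\eta A$. We fix $C_2$ larger than this constant. Then $\mathcal T(u)\in\mathcal U$, as required in Step 4.

\medskip
\noindent\textbf{Step 7: The initial data and the limit.} Let $u^N\in\mathcal U$ be a fixed point of $\mathcal T$. Put
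\[
\pi_n=(\rho_n-\sigma_n)^{1/2},\qquad\Pi^N=\Big(\sum_n\pi_n^2\Big)^{1/2},\qquad B^N=\Pi^Nx^\perp.
\]
Then $(u^N,B^N)$ is a finite energy Lipschitz solution of \eqref{mhd} on $[0,1]$. We estimate its data uniformly in $N$.

Consider a trajectory in the support of $\rho_n$ which starts at distance $r_*$ from the axis, and let $\Theta=\int_0^tA\dd t'$ along it. By \eqref{adm} and \eqref{traj},
\[
|\nabla X(t)|\le e^{(1+\eta')\Theta},\qquad1\ge r(t)\ge r_*e^{(1-\eta')\Theta-1}.
\]
Hence
\begin{equation}\label{grad}
r_*|\nabla X(t)|\le Cr(t)\,r_*^{-4\eta'}.
\end{equation}
We apply this at time $t_n$ for the plateau, where $r(t_n)\le R_n\le L_n$. For the holes we apply it at time $t^*$. On the support of $g_n$ we have
\[
r|\nabla\varphi|\le CF^3,\qquad r|\nabla g_n|\le CF^3h_n,\qquad|(\partial_t+u\cdot\nabla)g_n|\le CAh_n.
\]
Moreover, $|\nabla t^*|\le2|\nabla\varphi||\nabla X|/A$ by \eqref{traj}. Using \eqref{pos}, \eqref{init} and \eqref{grad}, we get at time $0$
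\[
\pi_n+r|\nabla\pi_n|\le CF^3h_n^{1/2}r^{-4\eta'}\mathbf 1_{\{r\le r_n\}}\le CF^3h_n^{1/2}r_n^{1-\beta}\,r^{\alpha-1},\qquad\beta=\alpha+4\eta'.
\]
The sequence $h_n^{1/2}r_n^{1-\beta}$ is geometric, with ratio $F$ raised to the power
\[
\tfrac\eta2+k-(1-\beta)(k+k').
\]
After division by $k$, this exponent tends to $1-\frac32(1-\alpha)$ as $k\to\infty$ and $\eta\to0$. The limit is negative precisely because $\alpha<\frac13$. So for $k$ large and $\eta$ small, we can sum over $n$ and obtain
\begin{equation}\label{data}
|B_0^N|+r|\nabla B_0^N|\le C_*r^\alpha,\qquad\operatorname{supp}B^N_0\subset\{|x|\le1\},
\end{equation}
with $C_*$ independent of $N$.

Cut $B^N_0$ smoothly into pieces supported in $\{r\sim2^{-j}\}$. Since $p>3$, we have $\|g\|_{\Bs^{3/p}_{p,1}}\le C\|g\|_p^{1-3/p}\|\nabla g\|_p^{3/p}$. So the $j$-th piece has norm at most $CC_*2^{-j(\alpha-1/p)}$, which is summable. Also $u_0^N=V(0)$ is bounded by $C\delta$ in $L^2\cap L^\infty\subset\Bs^{3/p-1}_{p,1}$. Here the constants may depend on $p$.

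By Lemma \ref{cont}, $(u^N,B^N)$ is the solution of \cite{LTY} with these data. Fix $T<1$. On $[0,T]$, the function $A$ is independent of $N$ for large $N$, and it is bounded. So $u^N$ is bounded in $L^\infty_T(W^{1,\infty})$, and Lemma \ref{cont}(ii) gives uniform Besov bounds.

A subsequence converges locally uniformly on $[0,1)\times\R^3$ to a solution $(u,B)$ of the form \eqref{form}. By Fatou's property it satisfies the same bounds. Each dyadic block is continuous in time, so $(u,B)\in E^p_T$ for all $T<1$. By uniqueness, it is the solution of \cite{LTY} for its initial data, which satisfy \eqref{data}.

The second inequality in \eqref{adm} passes to the limit in non-strict form. For $t\in[t_n,t_{n+1}]$ with $n\ge1$, we have $G^n\le\sup_sA(t,s)\le G^{n+1}$, and $1-t$ is comparable to $G^{-n}$. Hence $\|\nabla u(t)\|_\infty$ is comparable to $(1-t)^{-1}$ near $t=1$, and $T^*=1$. By \eqref{pos}, at time $t_n$ and at the point $(R_n/2,0,0)$,
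\[
|B|^2\ge\tfrac18h_nR_n^2=\tfrac18F^{-197}G^n\longrightarrow\infty.
\]

Finally, replace $(u,B)$ by $\kappa(u,B)(\kappa^2t,\kappa x)$, where $\kappa$ is a small power of $2$. The Besov norm of $u_0$ is unchanged, and it is small by the choice of $s_0$. The Besov norm of $B_0$ is multiplied by $\kappa$, and the constant $C_*$ by $\kappa^{1+\alpha}$. This gives the required smallness and completes the proof of Theorem \ref{main}.

\end{document}
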